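\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\newcommand{\cx}{\mathcal X}
\newcommand{\cn}{\mathcal N}
\newcommand{\cp}{\mathcal P}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\ce}{\mathcal E}
\newcommand{\ca}{\mathcal A}
\newcommand{\zz}{\mathbb Z}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Lipschitz Wavelets with Bounded Support on Spaces of Homogeneous Type
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 42C40; Secondary 46E36, 42B35, 30L99.\endgraf
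{\it Key words and phrases.} space of homogeneous type, Daubechies wavelet, bounded support, Lipschitz function, difference, Sobolev space.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}
\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad In this article, we prove that every doubling metric measure space has an orthonormal basis of wavelets which are both Lipschitz and boundedly supported. The basis comes from a multiresolution analysis whose orthonormal scaling functions have the same two properties. This extends the theorem of Daubechies, with the best regularity available in this generality, and answers with one basis two questions of Hyt\"onen and Tapiola. More generally, a space $(\cx,d,\mu)$ of homogeneous type has a basis of boundedly supported wavelets of H\"older order $\eta$ if and only if $d^\eta$ is equivalent to a metric. As applications, we characterize spaces defined by differences, including a space of endpoint smoothness one, and obtain Schauder bases of first order Sobolev spaces.}
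\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Coifman and Weiss \cite{cw71} showed that much of harmonic analysis needs neither translations nor dilations, but only a distance and a doubling measure. We first recall their setting.

\begin{definition}
A \emph{quasi-metric} on a non-empty set $\cx$ is a symmetric function $d:\cx\times\cx\to[0,\infty)$ which vanishes exactly on the diagonal and satisfies $d(x,z)\le A_0[d(x,y)+d(y,z)]$ for some constant $A_0$. Let $B(x,r):=\{y:\ d(x,y)<r\}$. The triple $(\cx,d,\mu)$ is a \emph{space of homogeneous type} if $\mu$ is a Borel measure, balls are measurable and, for some constant $C_{(\mu)}$ and all $x$ and $r$,
$$0<\mu(B(x,2r))\le C_{(\mu)}\mu(B(x,r))<\infty.$$
If $d$ is a metric, it is a \emph{doubling metric measure space}.
\end{definition}

On the real line, Daubechies \cite{d88} constructed orthonormal bases of regular wavelets with compact support. Their counterpart on $\cx$ is the following.

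\begin{definition}\label{dw}
Let $\eta\in(0,\infty)$ and $\delta\in(0,1)$. A family $\{u^k_\alpha:\ k\in\zz,\ \alpha\in\mathcal G_k\}$ of real functions, with centers $y^k_\alpha\in\cx$, is \emph{adapted of order $\eta$} if there exists a constant $C$ such that
\begin{enumerate}
\item[(i)] $u^k_\alpha=0$ outside $B(y^k_\alpha,C\delta^k)$;
\item[(ii)] for any $x,\ x'\in\cx$,
$$|u^k_\alpha(x)|\le\frac{C}{\sqrt{\mu(B(y^k_\alpha,\delta^k))}},\qquad
|u^k_\alpha(x)-u^k_\alpha(x')|\le\frac{C}{\sqrt{\mu(B(y^k_\alpha,\delta^k))}}\left[\frac{d(x,x')}{\delta^k}\right]^\eta;$$
\item[(iii)] each ball of radius $\delta^k$ contains $y^k_\alpha$ for at most $C$ indices $\alpha$.
\end{enumerate}
A \emph{Daubechies basis of order $\eta$} is such a family whose members have integral zero and form an orthonormal basis of $L^2(\cx)$, after $\mu(\cx)^{-1/2}$ is adjoined in case $\mu(\cx)<\infty$.
\end{definition}

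The first regular orthonormal wavelets on a general space of homogeneous type are due to Auscher and Hyt\"onen \cite{ah13}. They have a small H\"older exponent $\eta$ and exponential tails, and the construction of boundedly supported ones is stated in \cite{ah13} as an open problem. On metric spaces, Hyt\"onen and Tapiola \cite{ht14} reached every $\eta<1$, again with exponential tails and with a basis depending on $\eta$. These almost Lipschitz systems are still the ones in use; see, for instance, \cite{di26}. The wavelets of \cite{ah13} led to the Calder\'on reproducing formulae of He et al.\ \cite{hlyy} and to the Besov and Triebel--Lizorkin spaces of Wang et al.\ \cite{whhy}. Later, Wang et al.\ \cite{whyy} characterized these spaces by differences. All of this theory inherits the restriction that the smoothness is less than $\eta$.

Hyt\"onen and Tapiola \cite[Open problem 6.14(3) and (4)]{ht14} asked whether every doubling metric measure space has a basis of Lipschitz wavelets with exponential localization, and whether it has a basis of H\"older wavelets with bounded support. The aim of this article is to obtain both improvements at once.

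We prove that \emph{every doubling metric measure space has a Daubechies basis of order one}, with constants depending only on $C_{(\mu)}$ (see Theorem \ref{main}). We deduce that \emph{a space of homogeneous type has a Daubechies basis of order $\eta$ if and only if $d^\eta$ is equivalent to a metric} (see Theorem \ref{iff}). This determines the attainable regularity on each individual space, the endpoint included. No reverse doubling, lower bound or connectivity is assumed.

The rest of this article is arranged as follows.

In Section \ref{s2}, we fix nets, components and some constants.

In Section \ref{s3}, we construct spaces of Lipschitz functions which play the role of polynomials.

In Section \ref{s4}, we construct the wavelets and prove the two main theorems.

In Section \ref{s5}, we apply them to spaces defined by differences and to Sobolev spaces.

Let us describe the method. The estimates of \cite{ht14} lose a fixed factor from each generation to the next, which keeps $\eta$ below one. On $\mathbb R^n$, this loss is avoided by reproducing polynomials, as in the theory of subdivision \cite{cdm91}. We manufacture a substitute. Bump functions are sorted into boundedly many ranks, and each bump is modified at all finer scales until, locally, it is either exactly a combination of functions of lower rank or quantitatively independent of them. The modifications use a regularized maximum, so their costs telescope. The compactness argument which bounds the number of ranks is reminiscent of the finite dimensionality in Cheeger's theorem \cite{c99}. Orthogonality is then obtained without inverting a Gram matrix, which would create tails. We localize by a partition of unity $\sum\theta_c^2=1$, as for local cosine bases \cite{aww92}, and repair the resulting frame by a local version of Naimark's dilation. The idea of adding finer functions to reconcile orthogonality with compact support goes back to Donovan et al.\ \cite{dgh96}.

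We end with some notation. Functions are real valued, and $\la\cdot,\cdot\ra$ is the inner product of $L^2(\cx)$. We write $\Lip(f;E)$ for the Lipschitz constant of $f$ on $E$, $\Lip(f):=\Lip(f;\cx)$, and $\|f\|_E:=\sup_E|f|$. A set is \emph{$r$-separated} if its distinct points are at distance at least $r$. The symbol $f\ls g$ means $f\le Cg$, and $f\sim g$ means $f\ls g\ls f$. Except in Theorem \ref{iff}, $d$ is a metric. In Sections \ref{s2} to \ref{s4}, with the same exception, constants depend only on $C_{(\mu)}$.

\section{Preliminaries}\label{s2}

By doubling, an $r$-separated subset of a ball of radius $tr$ has a number of points bounded in terms of $t$ and $C_{(\mu)}$. Hence there exist integers $n_1,\ n_2,\ n_3$ such that, for any $r>0$,
\begin{itemize}
\item every $r$-separated set is the union of $n_1$ sets which are $30r$-separated;
\item among any $n_2$ functions on $B(z,10r)$ which are $2$-Lipschitz and vanish at $z$, there are two whose difference is at most $r/16$ everywhere;
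\item an $r$-separated subset of a ball of radius $4r$ has at most $n_3$ points.
\end{itemize}
For the first assertion, use greedy coloring. For the second, round the values on an $r/200$-net to multiples of $r/100$. We fix
\begin{gather*}
D:=n_1n_2,\qquad n_0:=(D+1)n_3,\qquad A:=180n_0,\\
R:=5AD,\qquad S:=(D+2)(R+3),\qquad L:=3S.
\end{gather*}

Let $\sigma\in(0,1/10]$, to be fixed in Section \ref{s3}, and $r_k:=\sigma^k$ for $k\in\zz$. Let $\cn_k$ be a maximal $r_k$-separated subset of $\cx$. The \emph{$k$-components} of $\cx$ are the classes of the equivalence relation generated by $d(x,y)<10r_k$. If $x$ belongs to the $k$-component $Y$, then $B(x,10r_k)\subset Y$, and we write $B_Y(x,t):=B(x,t)\cap Y$. Each $(k+1)$-component lies in a $k$-component. A $k$-component is \emph{thin} if its diameter is at most $Ar_k$, and \emph{thick} otherwise.

\begin{lemma}\label{room}
If $x$ belongs to a thick $k$-component $Y$, then $B_Y(x,Ar_k/2)$ contains $3n_0$ points of $\cn_{k+1}$ which are $10r_k$-separated.
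\end{lemma}

\begin{proof}
Some point of $Y$ is at distance more than $90n_0r_k$ from $x$. Join it to $x$ by a chain with steps shorter than $10r_k$. For each $j\in\{0,\dots,3n_0-1\}$, this chain has a point whose distance to $x$ lies in $[30jr_k,(30j+10)r_k)$. Move each of these points by less than $r_{k+1}$ to a point of $\cn_{k+1}$.
\end{proof}

\begin{lemma}\label{chain}
Let $u=(u_1,\dots,u_n)$ satisfy $|u_i|\le C_0$ on $B(x,r)$ and $\Lip(u_i;B(x,r))\le C_0/r$, and let $\Phi\in C^2(\mathbb R^n)$. Then $p:=\sum_i\partial_i\Phi(u(x))u_i$ satisfies
$$\Lip(\Phi(u)-p;B(x,t))\le Ct/r^2\qquad\text{for any }t\in(0,r],$$
where $C$ depends only on $n$, $C_0$ and $\Phi$.
\end{lemma}

\begin{proof}
For $v,\ w\in B(x,t)$, we have $|\nabla\Phi-\nabla\Phi(u(x))|\le Ct/r$ on the segment from $u(v)$ to $u(w)$. Apply the mean value theorem.
\end{proof}

\section{Lipschitz functions of polynomial type}\label{s3}

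This section is devoted to the following proposition. It does not involve the measure, except through $n_1$, $n_2$ and $n_3$.

\begin{proposition}\label{poly}
There exist constants $\sigma\in(0,1/(600L)]$ and $K$ such that, for any even $k_0\in\zz$, there are vector spaces $\cp_{k_0}\subset\cp_{k_0+1}\subset\cdots$ of bounded Lipschitz functions which contain the constants and have the following properties for $k\ge k_0$.
\begin{enumerate}
\item[\rm(i)] If $k$ is even and $z\in\cn_k$, there exists $g_{k,z}\in\cp_{k+1}$ with $0\le g_{k,z}\le4r_k$ and $\Lip(g_{k,z})\le K$, such that $g_{k,z}\ge r_k/2$ on $B(z,2r_k)$ and $g_{k,z}=0$ outside $B(z,4r_k)$.
\item[\rm(ii)] The restriction of $\cp_k$ to any ball of radius $Lr_k$ has dimension at most $D+1$.
\item[\rm(iii)] If $k$ is odd, every element of $\cp_k$ is constant on each thin $k$-component.
\item[\rm(iv)] If $k$ is odd and $x$ belongs to the $k$-component $Y$, there exists $\varrho\in[Sr_k,(2S-3)r_k]$ such that, for any $q\in\cp_k$,
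$$\Lip(q;B_Y(x,\varrho+3r_k))\le Kr_k^{-1}\|q\|_{B_Y(x,\varrho)}.$$
\end{enumerate}
\end{proposition}

We first prove two lemmas on modifying a single function. In them, $H\ge A$ is a number with $600LH^2\sigma\le1$, and $\{\cq_k\}$ is an increasing sequence of vector spaces of functions containing the constants.

\begin{definition}
A \emph{state of level $k$} consists of a function $g_k$, a function $\Lambda_k:\cx\to(0,1]$, and elements $p_{k,x}\in\cq_k$, $x\in\cx$, such that, for any $x\in\cx$ and $t\in(0,r_k]$,
\begin{equation}\label{state}
\Lip(g_k-p_{k,x};B(x,t))\le\Lambda_k(x)\left(1+60H^2\frac t{r_k}\right),\qquad
\Lip(\log\Lambda_k)\le\frac{60H^2}{r_k}.
\end{equation}
Given a state of level $k-1$, a \emph{target at $y$} is an element $p\in\cq_k$ such that
$$\|g_{k-1}-p\|_{B(y,10r_k)}\le\Lambda_{k-1}(y)r_k/8,\qquad \Lip(g_{k-1}-p;B(y,10r_k))\le H\Lambda_{k-1}(y).$$
\end{definition}

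Since $60H^2L\sigma\le1/10$, a state of level $k-1$ satisfies, on $B(x,Lr_k)$,
\begin{equation}\label{slow}
\Lip(g_{k-1}-p_{k-1,x};B(x,Lr_k))\le2\Lambda_{k-1}(x),\qquad
\tfrac12\Lambda_{k-1}(x)\le\Lambda_{k-1}\le2\Lambda_{k-1}(x).
\end{equation}

\begin{lemma}\label{surgery}
Suppose we are given a state of level $k-1$, a set of points $y$, called sites, each with a target $p^y$, and a family $\mathcal F$ of thin $k$-components on each of which all elements of $\cq_k$ are constant. Assume that the balls $B(y,10r_k)$ and the members of $\mathcal F$ are pairwise disjoint. Then there exists a state of level $k$ such that
\begin{enumerate}
\item[\rm(i)] $g_k=p^y+\Lambda_{k-1}(y)r_k/4$ on $B(y,6r_k)$ and $g_k\ge g_{k-1}$ on $B(y,8r_k)$ for each site $y$; on each $Y\in\mathcal F$, $g_k$ is constant and equal to a value of $g_{k-1}$ on $Y$; elsewhere, $g_k=g_{k-1}$;
\item[\rm(ii)] $|g_k-g_{k-1}|\le2A\Lambda_{k-1}r_k$ and $\Lambda_k\le\Lambda_{k-1}$;
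\item[\rm(iii)] $\Lip(p_{k,x}-p_{k-1,x};B(x,r_k))\le8H[\Lambda_{k-1}(x)-\Lambda_k(x)]$ for any $x\in\cx$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r:=r_k$, $g:=g_{k-1}$, $\Lambda:=\Lambda_{k-1}$ and $p_x:=p_{k-1,x}$. Let $\Theta(s)$ be $0$ for $s\le-1$, $(1+s)^2/4$ for $|s|\le1$, and $s$ for $s\ge1$. Then $0\le\Theta'\le1$ and $\Lip(\Theta')\le1/2$. For a site $y$, put $\lambda:=\Lambda(y)$, $p:=p^y$ and $\varepsilon:=\lambda r/8$, and define on $B(y,10r)$
$$\rho:=\frac\lambda4\min\{r,7r-d(\cdot,y)\},\qquad u:=\frac{p+\rho-g}{\varepsilon},\qquad
g_k:=g+\varepsilon\Theta(u),\qquad\chi:=\Theta'(u).$$
Then $u\le3$ and $\Lip(u;B(y,10r))\le10H/r$. Moreover, $u\ge1$ on $B(y,6r)$ and $u\le-1$ outside $B(y,8r)$. Outside all the balls $B(y,10r)$, define $g_k$ as prescribed in (i) and put $\chi:=0$. Finally, let
$$\Lambda_k:=(1-\chi/2)\Lambda,\qquad p_{k,x}:=p_x+\chi(x)(p-p_x),$$
where $p$ is the target of the ball containing $x$ when $\chi(x)\ne0$.

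Assertion (i) is clear. On a ball $B(y,10r)$, (ii) follows from $3\varepsilon\le\Lambda r$. On $Y\in\mathcal F$, it follows from \eqref{slow}, because $p_x$ is constant on $Y$. If $\chi(x)\neq0$, then $B(x,r)\subset B(y,10r)$ for some site $y$ and
$$\Lip(p-p_x;B(x,r))\le H\lambda+2\Lambda(x)\le4H\Lambda(x),$$
which gives (iii).

It remains to check \eqref{state}. We have $\Lip(\chi)\le5H/r$, and hence $\Lip(\log\Lambda_k)\le(60H^2\sigma+5H)/r\le60H^2/r$. Let $t\le r$. If $x$ lies in no ball $B(y,9r)$, then $p_{k,x}=p_x$, $\Lambda_k(x)=\Lambda(x)$ and, on $B(x,r)$, the function $g_k-p_x$ is either $g-p_x$ or a constant. So \eqref{state} holds at $x$. If $x\in B(y,9r)$, then, on $B(x,t)$,
$$g_k-p_{k,x}=[1-\chi(x)](g-p_x)+\chi(x)\rho+\varepsilon[\Theta(u)-\chi(x)u].$$
Here $\Lip(\rho)\le\Lambda(x)/2$. Between two values of $u$ on $B(x,t)$, we have $|\Theta'-\chi(x)|\le5Ht/r$. So the last term has Lipschitz constant at most $50H^2\varepsilon t/r^2\le25H^2\Lambda_k(x)t/r$. Therefore,
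\begin{align*}
\Lip(g_k-p_{k,x};B(x,t))
&\le[1-\chi(x)]\Lambda(x)\left(1+60H^2\sigma\frac tr\right)+\frac{\chi(x)\Lambda(x)}2+25H^2\Lambda_k(x)\frac tr\\
&\le\Lambda_k(x)\left(1+60H^2\frac tr\right).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{limit}
Let $g_n$ be $1$-Lipschitz, $\Lambda_n:=1$ and $p_{n,x}:=0$. Let states of all levels $k>n$ be obtained by successive applications of Lemma \ref{surgery}. Then $g:=\lim_kg_k$ exists,
\begin{equation}\label{tail}
|g-g_k|\le4A\Lambda_kr_{k+1}\qquad\text{for any }k\ge n,
\end{equation}
$\Lip(g)\le300H^2$ and, for any $k>n$ and $x\in\cx$,
\begin{equation}\label{reduced}
\Lip(g-p_{k-1,x};B(x,Lr_k))\le300H^2\Lambda_{k-1}(x).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{surgery}(ii) gives \eqref{tail}. Let $\lambda:=\Lambda_{k-1}(x)$ and let $v\ne w$ belong to $B(x,Lr_k)$. Choose $l\ge k-1$ with $r_{l+1}\le d(v,w)<r_l$, and write
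$$g-p_{k-1,x}=(g-g_l)+(g_l-p_{l,v})+(p_{l,v}-p_{k-1,v})+(p_{k-1,v}-g_{k-1})+(g_{k-1}-p_{k-1,x}).$$
We estimate the five increments between $v$ and $w$ in units of $\lambda d(v,w)$, using \eqref{slow} throughout. The first is at most $16A$ by \eqref{tail}. The second and the fourth are each at most $2+120H^2$ by \eqref{state}. The third is at most $16H$, because the bounds in Lemma \ref{surgery}(iii) telescope. The fifth is at most $2$. This proves \eqref{reduced}.

The bound on $\Lip(g)$ follows from \eqref{reduced} with $k=n+1$ when $d(v,w)<Lr_{n+1}$, and from \eqref{tail} with $k=n$ otherwise.
\end{proof}

We can now prove the proposition.

\begin{proof}[Proof of Proposition \ref{poly}]
\emph{Step 1) The induction.} Let $H_0:=A$, $K_0:=1$ and, for $i\in\{1,\dots,D\}$,
$$H_i:=2+\max\{LK_{i-1},300H_{i-1}^2\},\qquad K_i:=10^5DLH_i^2K_{i-1}.$$
Put $R_i:=5Ai$, $\epsilon:=1/(16D)$ and $\sigma:=1/(600LH_D^2)$. Split each $\cn_k$ into $n_1$ classes which are $30r_k$-separated, and associate with $i$ the class numbered $i$ modulo $n_1$. Each class is then associated with $n_2$ values of $i$.

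For $i=1,\dots,D$ in turn, we construct the \emph{functions of rank $i$}. Each is \emph{created} at an even level $n\ge k_0$ and is a limit as in Lemma \ref{limit}. All functions of one rank are completed, at all levels, before the next rank is started. Let $\cp^i_k$ be the linear span of $1$ and the functions of rank at most $i$ created at levels less than $k$. We prove the following assertions, which are trivial for $i=0$.
\begin{enumerate}
\item[(a$_i$)] The restriction of $\cp^i_k$ to any ball of radius $Lr_k$ has dimension at most $i+1$.
\item[(b$_i$)] For odd $k$, the elements of $\cp^i_k$ are constant on each thin $k$-component.
\item[(c$_i$)] Let $k$ be odd, $x$ a point of a thick $k$-component $Y$, $t\in[10,2S]$ and $q\in\cp^i_k$. Then there exists $\tilde q\in\cp^i_k$ with $\tilde q=q$ on $B_Y(x,tr_k)$ and
$$\Lip(\tilde q;B(x,Lr_k))\le K_ir_k^{-1}\|q\|_{B_Y(x,(t+R_i)r_k)}.$$
\end{enumerate}

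\emph{Step 2) Construction of rank $i$.} Assume the three assertions for $i-1$. We use the two lemmas with $H:=H_i$ and $\cq_k:=\cp^{i-1}_k$. A function is \emph{$k$-trivial on $E$} if it agrees on $E$ with an element of $\cq_k$. We go through the levels $k\ge k_0$ in increasing order. At level $k$, each function of rank $i$ created earlier passes from $g_{k-1}$ to $g_k$ by Lemma \ref{surgery}, with the following data.

\emph{Even $k$.} We take $\mathcal F:=\emptyset$. A point $z\in\cn_k$ of the class associated with $i$ is a site if $g_{k-1}$ is not $k$-trivial on $B(z,Lr_k)$ and a target at $z$ exists. After all earlier functions have been treated, we examine each $z$ of this class. If, for every earlier function of rank $i$, $g_k$ is $k$-trivial on $B(z,6r_k)$, then we create a new function at $(k,z)$, starting from $g_k:=\max\{3r_k-d(\cdot,z),0\}$.

\emph{Odd $k$.} We let $\mathcal F$ consist of all thin $k$-components, which (b$_{i-1}$) permits. In each thick $k$-component $Y$, choose a maximal $2Ar_k$-separated set of points $z$, called stations. For each station $z$, Lemma \ref{room} gives $10r_k$-separated points $y_0,\dots,y_D$ in $B_Y(z,Ar_k/2)$. By (a$_{i-1}$), after relabeling, there exist numbers $a_j$ with
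$$a_0=1,\qquad|a_j|\le1,\qquad\sum_{j=0}^Da_jp(y_j)=0\quad\text{for any }p\in\cq_k.$$
Put $\lambda:=\Lambda_{k-1}(y_0)$ and $U_z:=B_Y(z,(R_{i-1}+A)r_k)$. The point $y_0$ is a site if $g_{k-1}$ is not $k$-trivial on $B(z,Lr_k)$ and some $p\in\cq_k$ satisfies
\begin{equation}\label{test}
\|g_{k-1}-p\|_{U_z}\le\epsilon\lambda r_k.
\end{equation}
Such a $p$ is a target at $y_0$. Indeed, by \eqref{slow} and \eqref{test}, for a suitable constant $c$ we have $|p-p_{k-1,y_0}-c|\le L\lambda r_k$ on $B_Y(y_0,(10+R_{i-1})r_k)\subset U_z$. Then (c$_{i-1}$) with $t=10$ and \eqref{slow} give
$$\Lip(g_{k-1}-p;B(y_0,10r_k))\le(LK_{i-1}+2)\lambda\le H\lambda.$$
The balls of radius $10r_k$ around the sites lie in thick components and are disjoint, so Lemma \ref{surgery} applies.

If $y_0$ is a site, then $g_k(y_0)=p(y_0)+\lambda r_k/4$, while $g_k(y_j)=g_{k-1}(y_j)$ for $j\ge1$. Thus $\sum_ja_jg_k(y_j)\ge(1/4-D\epsilon)\lambda r_k=3\lambda r_k/16$, and hence
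\begin{equation}\label{mark}
\max_{0\le j\le D}|g_k(y_j)-p'(y_j)|\ge\epsilon\lambda r_k\qquad\text{for any }p'\in\cq_k.
\end{equation}

\emph{Step 3) Proof of {\rm(a$_i$)} and {\rm(b$_i$)}.} By the rules of Step 2, if $g_{l-1}$ is $l$-trivial on $B(w,2Lr_l)$, then $g_l(w)=g_{l-1}(w)$. Since $2L\sum_{l>k}r_l\le r_k/2$, induction on $l$ gives the following:
\begin{equation}\label{persist}
\text{if $g_k$ is $k$-trivial on $B(v,r_k)$, then $g_l=g_k$ on $B(v,r_k/2)$ for all $l\ge k$.}
\end{equation}
For odd $k$, the function $g_k$ is constant on each thin $k$-component, so \eqref{persist} proves (b$_i$).

We claim that, for any $x$ and $k$, all but at most one of the functions of rank $i$ created at levels up to $k$ have $g_k$ $k$-trivial on $B(x,r_k)$. By induction and \eqref{persist}, at most one function created before level $k$ is an exception. Suppose that a function created at $(k,z)$ does not vanish on $B(x,r_k)$. Then $B(x,r_k)\subset B(z,6r_k)$. On this ball, all earlier functions are $k$-trivial by the rule of creation, and the other new functions vanish. This proves the claim.

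The claim at level $k-1$ and \eqref{persist} show that all but at most one of the limit functions of rank $i$ created before level $k$ are $k$-trivial on $B(x,Lr_k)$. This gives (a$_i$).

\emph{Step 4) Proof of {\rm(c$_i$)}.} Write $r:=r_k$ and $E:=B_Y(x,(t+R_i)r)\subset B(x,Lr)$. If $q$ is $k$-trivial on $E':=B_Y(x,(t+R_{i-1})r)$, we apply (c$_{i-1}$). Otherwise, by Step 3, $q=p+ag$ on $B(x,Lr)$, where $p\in\cq_k$, $a\in\mathbb R$, and $g$ is a function of rank $i$ which is not $k$-trivial on $E'$. Let $\lambda:=\Lambda_{k-1}(x)$. We claim that
\begin{equation}\label{read}
\|g_k-p'\|_E\ge\epsilon\lambda r/2\qquad\text{for any }p'\in\cq_k.
\end{equation}
Let $W:=B_Y(x,(t+R_{i-1}+3A)r)$, and let $z\in Y$ be a station with $d(x,z)<2Ar$. Then $U_z\subset W\subset B(z,Lr)$. We consider two cases.

{\it Case 1)} For some site $y$ of $g$ at level $k$, the ball $B(y,10r)$ meets $W$. Then the points $y_0,\dots,y_D$ attached to this site lie in $E$, and \eqref{read} follows from \eqref{mark} and \eqref{slow}.

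{\it Case 2)} There is no such site. Then $g_k=g_{k-1}$ on $W$, and the station $z$ gives no site. If $g_{k-1}$ were $k$-trivial on $W$, then \eqref{persist} would make $g$ $k$-trivial on $E'$. So $g_{k-1}$ is not $k$-trivial on $B(z,Lr)$, and therefore \eqref{test} fails at $z$ for every $p'\in\cq_k$. Together with \eqref{slow}, this gives \eqref{read}.

By \eqref{tail} and \eqref{slow}, $|g-g_k|\le8A\sigma\lambda r\le\epsilon\lambda r/4$ on $E$. So \eqref{read} yields $|a|\le4\|q\|_E/(\epsilon\lambda r)$. Let $h:=a(g-p_{k-1,x}-c)\in\cp^i_k$, where the constant $c$ makes $h(x)=0$. By \eqref{reduced},
$$\Lip(h;B(x,Lr))\le1200H_i^2\epsilon^{-1}r^{-1}\|q\|_E,\qquad\|h\|_E\le1200H_i^2\epsilon^{-1}L\|q\|_E.$$
On $B(x,Lr)$, the function $q-h$ agrees with some $p''\in\cq_k$. Apply (c$_{i-1}$) to $p''$ and add $h$ to the resulting function. This proves (c$_i$) and completes the induction.

\emph{Step 5) Conclusion.} Let $\cp_k:=\cp^D_k$ and $K:=K_D$. Then (ii) and (iii) are (a$_D$) and (b$_D$).

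For (iv), we may assume that $Y$ is thick. Let $s_n:=S+n(R+3)$ for $n\in\{0,\dots,D+1\}$. By (ii), there is an $n\le D$ for which the restrictions of $\cp_k$ to $B_Y(x,s_nr_k)$ and to $B_Y(x,s_{n+1}r_k)$ have the same dimension. Then the function $\tilde q$ given by (c$_D$) with $t=s_n$ agrees with $q$ on the larger set as well. Thus (iv) holds with $\varrho:=(s_n+R)r_k$.

For (i), note that a function created at $(k,z)$ has all the required properties, by Lemma \ref{surgery}(i), Lemma \ref{limit} and \eqref{persist}. Suppose that no function is created at $(k,z)$. Then each of the $n_2$ ranks $i$ associated with the class of $z$ has a function $g^i$, created before level $k$, such that $g^i_k$ is not $k$-trivial on $B(z,6r_k)$. Hence $z$ was not a site for $g^i$, and $g^i_k=g^i_{k-1}$ on $B(z,10r_k)$. It follows that $g^i_{k-1}$ has no target at $z$.

Let $\lambda_i:=\Lambda^i_{k-1}(z)$ and
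$$u_i:=\lambda_i^{-1}(g^i_{k-1}-p^i_{k-1,z}-c_i),\qquad\tilde u_i:=\lambda_i^{-1}(g^i-p^i_{k-1,z}-c_i)\in\cp^i_k,$$
where the constant $c_i$ makes $u_i(z)=0$. On $B(z,10r_k)$, by \eqref{slow}, \eqref{tail} and \eqref{reduced}, the function $u_i$ is $2$-Lipschitz, $|\tilde u_i-u_i|\le8A\sigma r_k\le r_k/16$, and $\tilde u_i$ is $300H_i^2$-Lipschitz. By the choice of $n_2$, there exist $j<i$ with $|u_i-u_j|\le r_k/16$ on this ball. Then $p:=p^i_{k-1,z}+c_i+\lambda_i\tilde u_j$ belongs to $\cp^{i-1}_k$, and $g^i_{k-1}-p=\lambda_i(u_i-\tilde u_j)$. Since $2+300H_j^2\le H_i$, the function $p$ is a target for $g^i_{k-1}$ at $z$. This contradiction proves (i) and finishes the proof of Proposition \ref{poly}.
\end{proof}

\section{Lipschitz wavelets with bounded support}\label{s4}

The following theorem is the main result of this article.

\begin{theorem}\label{main}
Let $(\cx,d,\mu)$ be a doubling metric measure space. Then $\cx$ has a Daubechies basis $\{\psi^j_\alpha\}$ of order $1$. Moreover, there exists a family $\{\varphi^j_a\}$, adapted of order $1$ with the same $\delta$, such that, for any $j\in\zz$,
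\begin{enumerate}
\item[\rm(i)] $\{\varphi^j_a\}_a$ is orthonormal, and $\sum_a\la1,\varphi^j_a\ra\varphi^j_a=1$ on $\cx$;
\item[\rm(ii)] $\{\varphi^j_a\}_a\cup\{\psi^j_\alpha\}_\alpha$ is an orthonormal basis of the closed span of $\{\varphi^{j+1}_b\}_b$;
\item[\rm(iii)] each $\varphi^j_a$ and each $\psi^j_\alpha$ vanishes outside the ball of radius $\delta^j$ around its center.
\end{enumerate}
The number $\delta$ and the constants in Definition \ref{dw} depend only on $C_{(\mu)}$.
\end{theorem}

The proof needs two lemmas and some notation. Let $m\in\mathbb N$ be a large integer, to be chosen later, and let $j_0\in\zz$. We apply Proposition \ref{poly} with $k_0:=2mj_0$ and put, for $j\ge j_0$,
$$\delta:=\sigma^{2m},\qquad k(j):=2mj+1,\qquad t_j:=r_{k(j)}=\sigma\delta^j,\qquad\ell_j:=St_j,\qquad\cR_j:=\cp_{k(j)}.$$
Then $8\ell_{j+1}\le t_j$, $13\ell_j\le\delta^j$ and $\cp_{k(j)+2}\subset\cR_{j+1}$. \emph{Until $m$ is chosen, all constants are independent of $m$ and $j_0$}; they may depend on $\sigma$.

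A function $u$ is \emph{$j$-regular with bound $\beta$} if, for any $x\in\cx$, we have $|u(x)|\le\beta$ and $\Lip(u;B(x,t_j))\le\beta/t_j$, and there exists $p\in\cR_{j+1}$ with
$$\Lip(u-p;B(x,t))\le\beta t/t_j^2\qquad\text{for any }t\in(0,t_j].$$

In each $k(j)$-component, choose a maximal $\ell_j$-separated subset, and let $Z_j$ be the union of these subsets. The set $Z_j$ is $10t_j$-separated. For $c\in Z_j$, let $Y$ denote its $k(j)$-component, and put
$$B^j(c,t):=B_Y(c,t),\qquad V_c:=\mu(B(c,t_j)).$$
We call $c$ thin or thick according as $Y$ is. A thin component contains exactly one point of $Z_j$.

\begin{lemma}\label{frame}
For any $j\ge j_0$, there exist functions $\theta_c$, $c\in Z_j$, vanishing outside $B^j(c,2\ell_j)$, with $\sum_c\theta_c^2=1$ and the following property. The space $\theta_c\cR_j$ has dimension at most $D+1$ and, if $e\in\theta_c\cR_j$ has $L^2(\cx)$ norm one, then $\theta_ce$ is $j$-regular with bound $CV_c^{-1/2}$.
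\end{lemma}

\begin{proof}
Write $k:=k(j)$. For $c\in Z_j$, take $\varrho$ from Proposition \ref{poly}(iv), and let $B_c:=B^j(c,\varrho)$ and $B_c^+:=B^j(c,\varrho+3t_j)$. Define
$$G_c:=r_{k+1}^{-1}\sum_{w\in\cn_{k+1},\ d(w,B_c)<r_{k+1}}g_{k+1,w}\in\cR_{j+1},\qquad
\theta_c:=G_c\Big(\sum_{c'\in Z_j}G_{c'}^2\Big)^{-1/2}.$$
We have $G_c\ge1/2$ on $B_c$, $0\le G_c\ls1$ and $\Lip(G_c)\ls1/t_j$. Every ball of radius $t_j$ on which $G_c$ does not vanish identically lies in $B_c^+$. The sets $B_c$ cover $\cx$, so $\sum_cG_c^2\ge1/4$. Consequently, $\Lip(\theta_c)\ls1/t_j$ and $\theta_c\gtrsim1$ on $B_c$. The bound on the dimension is Proposition \ref{poly}(ii).

Let $e=\theta_cq$ with $q\in\cR_j$, and $\kappa:=\|q\|_{B_c}$. By Proposition \ref{poly}(iv),
$$\|q\|_{B_c^+}+t_j\Lip(q;B_c^+)\ls\kappa.$$
Choose $x\in B_c$ with $|q(x)|\ge\kappa/2$. Then $|e|\gtrsim\kappa$ on a ball around $x$ of radius comparable to $t_j$. Hence $\kappa\ls V_c^{-1/2}$.

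On a ball of radius $t_j$ contained in $B_c^+$, we have
$$V_c^{1/2}\theta_ce=G_c^2\,(V_c^{1/2}q)\,\Psi\Big(\sum_{c'}G_{c'}^2\Big),$$
where $\Psi$ is a fixed smooth function on $\mathbb R$ equal to $1/s$ for $s\ge1/4$, and only boundedly many $G_{c'}$ occur. Lemma \ref{chain} now gives the regularity.
\end{proof}

Choose an orthonormal basis of each $\theta_c\cR_j$, and list all these functions as $\{e_a\}_{a\in I_j}$. Let $c(a)\in Z_j$ be the point to which $e_a$ belongs, and $\Pi_c$ the orthogonal projection onto $\theta_c\cR_j$. We regard the sets $Z_j$, and likewise the sets $I_j$, as disjoint for different $j$. Put
$$f_a:=\theta_{c(a)}e_a,\qquad T_ju:=\sum_{a\in I_j}\la u,f_a\ra f_a=\sum_{c\in Z_j}\theta_c\Pi_c(\theta_cu).$$
These sums are locally finite. We have $T_jq=q$ for any $q\in\cR_j$ and, for any $u,\ v\in L^2(\cx)$,
\begin{equation}\label{defect}
\la u,v\ra-\la T_ju,v\ra=\sum_{c\in Z_j}\big\la(I-\Pi_c)(\theta_cu),(I-\Pi_c)(\theta_cv)\big\ra.
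\end{equation}
In particular, $T_j$ is self-adjoint and $0\le T_j\le I$. If $c$ is thin, with component $Y$, then $\theta_c=\mathbf 1_Y$. By Proposition \ref{poly}(iii), exactly one index $a$ then has $c(a)=c$, and we take $f_a=\mu(Y)^{-1/2}\mathbf 1_Y$. An index $a$ is called thin or thick according as $c(a)$ is.

\begin{lemma}\label{dilate}
For any $j\ge j_0$, there exist functions $\phi_a$, $a\in I_j$, which vanish outside $B^j(c(a),5\ell_j)$, are $j$-regular with bound $CV_{c(a)}^{-1/2}$, and satisfy
\begin{enumerate}
\item[\rm(i)] $\la T_{j+1}\phi_a,\phi_b\ra=\delta_{ab}$ (the Kronecker symbol) for any $a,\ b\in I_j$;
\item[\rm(ii)] $\sum_{a\in I_j}\la q,f_a\ra\phi_a=q$ for any $q\in\cR_j$;
\item[\rm(iii)] $\phi_a=f_a$ if $a$ is thin.
\end{enumerate}
Moreover, there exist orthonormal functions $h_a\in\cR_{j+1}$, indexed by the thick $a\in I_j$, which vanish outside $B^j(c(a),At_j)$ and are orthogonal to all $\phi_b$, $b\in I_j$.
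\end{lemma}

\begin{proof}
Call $a\in I_j$ a \emph{neighbor} of $c\in Z_j$ if $c(a)\in B^j(c,4\ell_j)$. Each $c$ has at most $(D+1)n_3=n_0$ neighbors.

Let $c$ be thick. By Lemma \ref{room}, there exist $3n_0$ functions $g_{k(j)+1,w}$ with disjoint supports in $B^j(c,At_j)$. They are orthogonal to $f_a$ unless $a$ is a neighbor of $c$. Hence their span contains two mutually orthogonal subspaces $\ca_c$ and $\ca'_c$, each of dimension $n_0$ and orthogonal to every $f_a$, $a\in I_j$. Subspaces attached to different $c$ have disjoint supports. Their elements belong to $\cR_{j+1}$, so they are fixed by $T_{j+1}$. By Proposition \ref{poly}(i) and the disjointness of the supports, their unit vectors are $j$-regular with bound $CV_c^{-1/2}$. For the indices $a$ with $c(a)=c$, choose the $h_a$ to be orthonormal in $\ca'_c$.

Assign to each $c'\in Z_{j+1}$ a point $\pi(c')=c\in Z_j$ with $c'\in B^j(c,\ell_j)$. For $a\in I_j$ and $c\in Z_j$, define the following vector in a finite direct sum of copies of $L^2(\cx)$:
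$$\Delta_{a,c}:=\Big(\mathbf 1_{\{c(a)=c\}}e_a-\theta_cf_a,\ \big\{(I-\Pi_{c'})(\theta_{c'}f_a)\big\}_{\pi(c')=c}\Big).$$
It vanishes unless $a$ is a neighbor of $c$. It also vanishes if $c$ is thin, because then $\theta_c=\mathbf 1_Y$ and $f_a=e_a$ is constant on $Y$. The inner products of the first coordinates of $\Delta_{a,c}$ and $\Delta_{b,c}$, summed over $c$, give $\delta_{ab}-\la f_a,f_b\ra$, since $\sum_c\theta_c^2=1$. By \eqref{defect} for $T_{j+1}$, we obtain
\begin{equation}\label{gram}
\sum_{c\in Z_j}\la\Delta_{a,c},\Delta_{b,c}\ra=\delta_{ab}-\la T_{j+1}f_a,f_b\ra.
\end{equation}
In particular, $\|\Delta_{a,c}\|\le1$. For $q\in\cR_j$, the identities $T_jq=q$, $\Pi_c(\theta_cq)=\theta_cq$ and $\Pi_{c'}(\theta_{c'}q)=\theta_{c'}q$ give
\begin{equation}\label{kill}
\sum_{a\in I_j}\la q,f_a\ra\Delta_{a,c}=0.
\end{equation}

For thick $c$, the span of $\{\Delta_{a,c}\}_a$ has dimension at most $n_0$. Let $\iota_c$ be a linear isometry of this span into $\ca_c$, and define
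$$\phi_a:=f_a+\sum_{c\ \mathrm{thick}}\iota_c\Delta_{a,c}.$$
The support, the regularity, (iii) and the orthogonality to the functions $h_a$ follow from the construction. The added terms are fixed by $T_{j+1}$ and orthogonal to every $f_b$, so \eqref{gram} gives (i). Finally, (ii) follows from $T_jq=q$ and \eqref{kill}.
\end{proof}

We are now ready to construct the basis.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1) Convergence in the Lipschitz norm.} Define
$$\ce_lu:=\sum_{a\in I_l}\la u,f_a\ra\phi_a.$$
By Lemmas \ref{frame} and \ref{dilate}, $\ce_l$ fixes each element of $\cR_l$, and the values of $\ce_lu$ on $B(x,t_l)$ depend only on the values of $u$ on $B(x,8\ell_l)$. If $u$ is bounded, then $\ce_lu$ is $l$-regular with bound $C\|u\|_\cx$. Moreover, if $u,\ v\in L^2(\cx)$ have bounded support, then
\begin{equation}\label{iso}
\la T_{l+1}\ce_lu,\ce_lv\ra=\sum_{a\in I_l}\la u,f_a\ra\la v,f_a\ra=\la T_lu,v\ra.
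\end{equation}

Fix $a\in I_j$. Put $u_j:=\phi_a$ and, for $l>j$,
$$u_l:=\ce_lu_{l-1},\qquad\omega_l:=\sup_{x\in\cx}\ \inf_{p\in\cR_l}\Lip(u_{l-1}-p;B(x,8\ell_l)).$$
By regularity, $\omega_{j+1}\ls V_{c(a)}^{-1/2}/t_j$. Let $l>j$, $x\in\cx$ and $\omega>\omega_l$. Choose $p\in\cR_l$ with $p(x)=u_{l-1}(x)$ and $\Lip(u_{l-1}-p;B(x,8\ell_l))\le\omega$, and let $v:=(u_{l-1}-p)\mathbf 1_{B(x,8\ell_l)}$. On $B(x,t_l)$, we have
$$u_l=p+\ce_lv,\qquad u_l-u_{l-1}=\ce_lv-v,$$
and $\ce_lv$ is $l$-regular with bound $C\omega t_l$. Since $8\ell_{l+1}=8S\delta t_l\le t_l$, it follows that
$$\|u_l-u_{l-1}\|_\cx\ls\omega_lt_l,\qquad\Lip(u_l-u_{l-1})\ls\omega_l,\qquad\omega_{l+1}\le C_1\delta\omega_l,$$
where $C_1$ does not depend on $m$. \emph{We now fix $m$ so that $C_1\delta\le1/2$.} Then $u_l$ converges uniformly to a function $\varphi^j_a$ with
\begin{equation}\label{bounds}
\|\varphi^j_a\|_\cx+t_j\Lip(\varphi^j_a)\ls V_{c(a)}^{-1/2}.
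\end{equation}
The operator $\ce_l$ enlarges supports by less than $7\ell_l$ and acts separately on each $k(l)$-component. So $u_l$ and $\varphi^j_a$ vanish outside $B^j(c(a),6\ell_j)$. Since $\ce_l1=1$, we also have $\varphi^j_a=f_a$ for thin $a$.

\emph{Step 2) The multiresolution analysis.} The operator $T_l$ fixes constants, and its kernel is $O(1/\mu(B(x,t_l)))$ and vanishes for $d(x,y)\ge4\ell_l$. Thus $T_lu\to u$ in $L^2(\cx)$ when $u$ is Lipschitz with bounded support. Recall that $T_l$ is a contraction. Iterating \eqref{iso} and passing to the limit, we find, for any $a,\ b\in I_j$,
$$\la\varphi^j_a,\varphi^j_b\ra=\la T_{j+1}\phi_a,\phi_b\ra=\delta_{ab}.$$
Since $h_b$ is fixed by $\ce_l$ and $T_l$ for all $l>j$, the same argument gives $\la\varphi^j_a,h_b\ra=\la\phi_a,h_b\ra=0$ for thick $b$.

Apply the subsequent operators $\ce_l$ to the locally finite expansions of $\ce_{j+1}\phi_a$, of $\ce_{j+1}h_a=h_a$, and of $\ce_j1=1$. In the limit,
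\begin{equation}\label{refine}
\varphi^j_a=\sum_{b\in I_{j+1}}\la\phi_a,f_b\ra\varphi^{j+1}_b,\qquad
h_a=\sum_{b\in I_{j+1}}\la h_a,f_b\ra\varphi^{j+1}_b,\qquad
1=\sum_{a\in I_j}\la1,f_a\ra\varphi^j_a.
\end{equation}
So the closed spans $\mathcal V_j$ of $\{\varphi^j_a\}_{a\in I_j}$ increase with $j$. Pairing the last identity with $\varphi^j_a$ gives $\la1,f_a\ra=\la1,\varphi^j_a\ra$, which proves (i) for $j\ge j_0$.

\emph{Step 3) The wavelets.} For thin $a$, put $h_a:=\varphi^j_a$. Then $\{h_a\}_{a\in I_j}$ is orthonormal. For $c\in Z_j$, let
$$J_c:=\{b\in I_{j+1}:\ c(b)\in B^j(c,2At_j)\}.$$
These sets are finite and pairwise disjoint. By \eqref{refine}, $h_a$ belongs to the span of $\{\varphi^{j+1}_b\}_{b\in J_{c(a)}}$. Complete $\{h_a\}_{c(a)=c}$ to an orthonormal basis of the span of $\{\varphi^{j+1}_b\}_{b\in J_c}$, and add the functions $\varphi^{j+1}_b$ with $b\notin\bigcup_cJ_c$. We obtain an orthonormal basis $\{h_a\}\cup\{\xi_\alpha\}$ of $\mathcal V_{j+1}$. Each $\xi_\alpha$ vanishes outside $B(y^j_\alpha,\ell_j)$ for some $y^j_\alpha\in Z_j\cup Z_{j+1}$.

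The functions $(\varphi^j_a-h_a)/\sqrt2$, with $a$ thick, are orthonormal. So
$$Uu:=u-\sum_{a\ \mathrm{thick}}\la u,\varphi^j_a-h_a\ra(\varphi^j_a-h_a)$$
is an orthogonal reflection of $\mathcal V_{j+1}$. It satisfies $Uh_a=\varphi^j_a$ for every $a\in I_j$. Hence the functions $\psi^j_\alpha:=U\xi_\alpha$ form an orthonormal basis of $\mathcal V_{j+1}\ominus\mathcal V_j$, which is (ii). They vanish outside $B(y^j_\alpha,13\ell_j)$, which gives (iii).

Each $\psi^j_\alpha$ is a combination, with coefficients at most one in absolute value, of boundedly many $\varphi^{j+1}_b$ centered within distance $2\delta^j$ of $y^j_\alpha$. So \eqref{bounds} gives Definition \ref{dw}(ii), and a count of dimensions gives Definition \ref{dw}(iii). By (i) and (ii), $\int\psi^j_\alpha\,d\mu=0$.

\emph{Step 4) All generations, and completeness.} Recall that $\mu(\cx)<\infty$ if and only if $\cx$ is bounded; see \cite[Lemma 8.1]{ah13}. If $\cx$ is bounded, choose $j_0$ with $\diam\cx<10t_{j_0}$. Then $\cx$ is a single thin $k(j_0)$-component, and $\mathcal V_{j_0}$ consists of the constants. For $j<j_0$, we take the normalized constant as the only scaling function, and no wavelets.

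If $\cx$ is unbounded, we let $j_0\to-\infty$. The sets $Z_j$ can be chosen independently of $j_0$, each center carries boundedly many functions of a given generation, and all the estimates are uniform in $j_0$. Balls are totally bounded. By the Arzel\`a--Ascoli theorem and a diagonal argument, along a subsequence the number of functions at each center is eventually constant and each function converges uniformly. The estimates, the orthogonality relations, the vanishing integrals and (i) pass to the limit. So does (ii), because it is equivalent to orthonormality together with the locally finite identity
$$\sum_b\varphi^{j+1}_b(x)\varphi^{j+1}_b(y)=\sum_a\varphi^j_a(x)\varphi^j_a(y)+\sum_\alpha\psi^j_\alpha(x)\psi^j_\alpha(y).$$

Finally, let $P_j$ be the orthogonal projection onto $\mathcal V_j$, and let $u$ be Lipschitz with bounded support. Such functions are dense in $L^2(\cx)$. By (i), $P_ju\to u$ in $L^2(\cx)$ as $j\to\infty$. If $\mu(\cx)=\infty$ and $x_0\in\cx$, then
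$$\|P_ju\|^2_{L^2(\cx)}\ls\frac{\|u\|^2_{L^1(\cx)}}{\mu(B(x_0,\delta^j))}\to0\qquad\text{as }j\to-\infty.$$
Together with (ii), this proves completeness in both cases, and hence Theorem \ref{main}.
\end{proof}

We can now determine the possible orders on any space of homogeneous type.

\begin{theorem}\label{iff}
Let $(\cx,d,\mu)$ be a space of homogeneous type and $\eta\in(0,\infty)$. Then $\cx$ has a Daubechies basis of order $\eta$ if and only if there exists a metric $\rho$ on $\cx$ with $\rho\sim d^\eta$.
\end{theorem}

\begin{proof}
If $\rho$ exists, apply Theorem \ref{main} to $(\cx,\rho,\mu)$ and replace $\delta$ by $\delta^{1/\eta}$.

Conversely, let $\{\psi^k_\alpha\}$ be such a basis, and $Q_ku:=\sum_\alpha\la u,\psi^k_\alpha\ra\psi^k_\alpha$. Write $[f]_\eta$ for the $\eta$-H\"older seminorm of $f$ with respect to $d$, and put
$$\rho(x,x'):=\sup\{|f(x)-f(x')|:\ [f]_\eta\le1\}.$$
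This function is symmetric, satisfies the triangle inequality, and is at most $d^\eta$. It remains to bound it from below.

Fix $x\ne x'$ and let $r:=d(x,x')$. By Mac\'ias and Segovia \cite{ms79}, there exist $\theta>0$ and a metric $\rho_0\sim d^\theta$. The function $u:=\max\{1-\rho_0(\cdot,x)/\rho_0(x,x'),0\}$ has bounded support, and $u(x)=1$, $u(x')=0$ and $[u]_\theta\ls r^{-\theta}$. By Definition \ref{dw} and the vanishing integrals,
$$\|Q_ku\|_\cx\ls(\delta^k/r)^\theta,\qquad[Q_ku]_\eta\ls\delta^{-k\eta}.$$
Thus $\sum_k[Q_ku(v)-Q_ku(w)]$ converges uniformly for $v$ and $w$ in bounded sets. Its sum equals $u(v)-u(w)$ almost everywhere, and hence everywhere by continuity. Choose $l$ with $\delta^l\sim r$ and $\sum_{k\ge l}\|Q_ku\|_\cx\le1/4$. Then $f:=\sum_{k<l}[Q_ku-Q_ku(x)]$ satisfies $[f]_\eta\ls r^{-\eta}$ and $|f(x)-f(x')|\ge1/2$. Therefore, $\rho(x,x')\gtrsim r^\eta$.
\end{proof}

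\begin{remark}
The constants in Theorem \ref{main} are very large, and we have not tried to improve them. The scaling functions may change sign and are not interpolating, so we make no claim about the separate question on Lipschitz splines in \cite[Open problem 6.14(2)]{ht14}.
\end{remark}

\section{Relations with spaces of Lipschitz type and Sobolev spaces}\label{s5}

In this section, we fix the system of Theorem \ref{main}, and constants may also depend on $s$, $p$ and $q$. For locally integrable $f$, let
$$P_kf:=\sum_a\la f,\varphi^k_a\ra\varphi^k_a,\qquad Q_kf:=\sum_\alpha\la f,\psi^k_\alpha\ra\psi^k_\alpha=P_{k+1}f-P_kf.$$
For $p\in[1,\infty]$, $q\in(0,\infty]$ and $s>0$, the seminorm of the space of Lipschitz type in \cite[Definition 3.6]{whyy} is $\|f\|_{\dot L(s,p,q;\cx)}:=\|\{\delta^{-ks}\Omega_k(f)\}_{k\in\zz}\|_{\ell^q}$, where
$$\Omega_k(f):=\left[\int_\cx\frac1{\mu(B(x,\delta^k))}\int_{B(x,\delta^k)}|f(x)-f(y)|^p\,d\mu(y)\,d\mu(x)\right]^{1/p},$$
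with an essential supremum when $p=\infty$. The difference characterization in \cite{whyy} requires $s<\eta<1$. Our single basis covers all $s<1$ and also gives a characterization at $s=1$.

\begin{theorem}\label{diff}
Let $p\in[1,\infty]$ and $f\in L^p(\cx)$.
\begin{enumerate}
\item[\rm(i)] If $s\in(0,1)$ and $q\in(0,\infty]$, then $\|f\|_{\dot L(s,p,q;\cx)}\sim\|\{\delta^{-ks}\|Q_kf\|_{L^p(\cx)}\}_{k\in\zz}\|_{\ell^q}$.
\item[\rm(ii)] $\|f\|_{\dot L(1,p,\infty;\cx)}\sim\sup_{k\in\zz}\|P_kf\|_{\dot L(1,p,\infty;\cx)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F_k(x)$ be the mean of $|f-f(x)|$ over $B(x,\delta^{k-1})$, and let $Q'_k$ be any partial sum of the series defining $Q_k$. Since $P_k1=1$ and $Q_k'1=0$, the kernel estimates give, when $d(x,x')\le\delta^k$,
\begin{equation}\label{point}
\begin{gathered}
|P_kf(x)-f(x)|+|Q'_kf(x)|\ls F_k(x),\\
|P_kf(x)-P_kf(x')|+|Q'_kf(x)-Q'_kf(x')|\ls\delta^{-k}d(x,x')F_k(x).
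\end{gathered}
\end{equation}
Also, $\|F_k\|_{L^p(\cx)}\le\Omega_{k-1}(f)\ls\|f\|_{L^p(\cx)}$. By the Lebesgue differentiation theorem, $P_kf\to f$ almost everywhere as $k\to\infty$. From \eqref{point}, we obtain
\begin{equation}\label{mod}
\Omega_l(P_kf)\ls\delta^{l-k}\Omega_{k-1}(f)\quad\text{if }l\ge k,\qquad
\Omega_l(P_kf)\ls\Omega_l(f)+\Omega_{k-1}(f)\quad\text{if }l<k.
\end{equation}
This gives one inequality in (ii), and Fatou's lemma gives the other.

For (i), \eqref{point} gives $\|Q_kf\|_{L^p(\cx)}\ls\Omega_{k-1}(f)$. Conversely, $Q_kf=P_{k+1}Q_kf$, so \eqref{mod} gives $\Omega_l(Q_kf)\ls\min\{1,\delta^{l-k}\}\|Q_kf\|_{L^p(\cx)}$. It also shows that $\Omega_l(P_kf)\to0$ as $k\to-\infty$. By Fatou's lemma,
$$\delta^{-ls}\Omega_l(f)\ls\sum_{k\in\zz}\min\{\delta^{(k-l)s},\delta^{(l-k)(1-s)}\}\,\delta^{-ks}\|Q_kf\|_{L^p(\cx)}.$$
Convolution with a two-sided geometrically decaying sequence is bounded on $\ell^q$, so (i) follows.
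\end{proof}

Recall that $f\in L^p(\cx)$ belongs to the Haj\l asz--Sobolev space $M^{1,p}(\cx)$ of \cite{h96} if it has a \emph{gradient} $g\in L^p(\cx)$, which means that $|f(x)-f(y)|\le d(x,y)[g(x)+g(y)]$ for $x$ and $y$ outside a null set. The norm is $\|f\|_{L^p(\cx)}+\inf_g\|g\|_{L^p(\cx)}$. Fix $x_0\in\cx$. Consider the functions $\varphi^0_a$ and $\psi^k_\alpha$ with $k\ge0$, and arrange them in a sequence $\{w_n\}$ along which $k+d(x_0,y)$ does not decrease, where $k$ is the generation and $y$ is the center.

\begin{theorem}\label{sob}
Let $p\in(1,\infty)$. The operators $U_Nf:=\sum_{n\le N}\la f,w_n\ra w_n$ are uniformly bounded on $M^{1,p}(\cx)$. If $M^{1,p}(\cx)$ is reflexive, then $\{w_n\}$ is a Schauder basis of it.
\end{theorem}

\begin{proof}
Let $M$ be the Hardy--Littlewood maximal operator and $g$ a gradient of $f$. Then $F_k\ls\delta^kMg$ almost everywhere. So \eqref{point} shows that $CMg$ is a gradient of $P_kf$ and of $Q'_kf$: use its second line if $d(x,x')\le\delta^k$, and its first line otherwise.

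Let $\tau$ be the value of $k+d(x_0,y)$ for $w_N$. Given $x$, put $n:=\lfloor\tau-d(x_0,x)\rfloor-2$. A function $w_i$ which does not vanish on $B(x,1)$ has its center in $B(x,2)$. Hence it occurs in $U_N$ if its generation is at most $n$, and does not occur if its generation is at least $n+5$. If $n\ge0$, then, on $B(x,1)$,
$$U_Nf=P_{n+1}f+\sum_{k=n+1}^{n+4}Q'_kf.$$
If $n<0$, only generations $0$ to $3$ occur there, and $\Lip(U_Nf;B(x,1))\ls Mf(x)$. In both cases, $|U_Nf|\ls Mf$ almost everywhere, which also controls pairs of points at distance at least one. Thus $C(Mf+Mg)$ is a gradient of $U_Nf$, and the uniform bound follows.

By \eqref{point} and dominated convergence, $U_Nf\to f$ in $L^p(\cx)$. If $M^{1,p}(\cx)$ is reflexive, it follows that $U_Nf\to f$ weakly in $M^{1,p}(\cx)$. So the span of $\{w_n\}$ is dense, and the uniform bound gives convergence in norm. The coefficients are unique by orthonormality.
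\end{proof}

\begin{remark}
If $\cx$ is complete and supports a $p$-Poincar\'e inequality with $p\in(1,\infty)$, then $M^{1,p}(\cx)$ coincides with the Newtonian space $N^{1,p}(\cx)$ and is reflexive; see \cite{c99,kz08,hkst}. Hence, on every such space, $N^{1,p}(\cx)$ has a Schauder basis of boundedly supported Lipschitz functions which is orthonormal in $L^2(\cx)$.
\end{remark}

\end{document}
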